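\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\p}{\partial}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fK}{\mathfrak K}
\newcommand{\bn}{\mathbf n}
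\newcommand{\htop}{h_{\rm top}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Chaos in the cubic Schr\"odinger equation]{KAM for horseshoes: positive topological entropy for the cubic Schr\"odinger equation on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the cubic Schr\"odinger equation
$$
iu_t=-\Delta u\pm|u|^2u
$$
on any flat torus of dimension $d\ge2$ has compact invariant sets of smooth functions on which its flow has positive topological entropy. On the standard torus of dimension $d\ge3$, and on the hexagonal two-torus, such sets exist in every $C^\infty$-neighbourhood of zero. The equation has no damping, forcing or external parameters, and the chaotic motion lasts for all time.

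We first find a horseshoe in the resonant dynamics of three standing waves of equal wavelength. Next we prove that, for suitable amplitudes, a part of this horseshoe which carries almost all of its symbolic entropy survives the coupling with the infinitely many elliptic modes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Schr\"odinger equation and the problem of hamiltonian chaos}
We study the equation
\begin{equation}\label{nls}
iu_t=-\Delta u+\sigma|u|^2u,\qquad u=u(t,x),\quad t\in\R,\ x\in\mathbf T,\quad \sigma=\pm1,
\end{equation}
where $\mathbf T$ is a flat torus of dimension $d$, for example $\T^d=\R^d/2\pi\Z^d$. A set $\fK\subset C^\infty(\mathbf T)$ is called invariant if the solutions which start in $\fK$ exist and stay in $\fK$ for all $t\in\R$. If $\fK$ is also compact, we denote by $\htop(\fK)$ the topological entropy of the time-one map on it.

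For $d=1$ the equation is integrable. For $d\ge2$ it is expected to be chaotic, and the standard way to make this precise is the following question.
\smallskip

\centerline{\emph{Does \eqref{nls} have a compact invariant set with $\htop>0$?}}
\smallskip

\noindent We prove that it does. Let us first recall what is known about chaos in PDEs.
\smallskip

\noindent a) Horseshoes have been constructed for damped and forced equations, starting with the work of Holmes and Marsden \cite{HM}; see \cite{BC}, and \cite{Li1} for a Schr\"odinger equation. There the damping makes the infinitely many oscillating modes hyperbolic. The survey \cite{Li2} describes the corresponding problem for hamiltonian perturbations of the cubic Schr\"odinger equation as largely open.

\noindent b) A conservative PDE is chaotic if it contains a chaotic ODE as an exact subsystem. This happens for the Euler equation on certain manifolds of high dimension \cite{TL}. No such subsystem is known for \eqref{nls}.

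\noindent c) The work closest to ours is that of Giuliani, Guardia, Martin and Pasquali \cite{GGMP}. They find horseshoes in truncated Birkhoff normal forms of the cubic wave, beam and Hartree equations on $\T^2$, and obtain solutions which follow them for a long but \emph{finite} time. They point out that, because of the elliptic directions, these horseshoes need not persist in the full equations. They also note that their construction does not apply to \eqref{nls}, for which their resonant models are integrable.
\smallskip

For \eqref{nls} itself, KAM theory provides invariant tori \cite{PP}; see \cite{Bou,EK} for equations with parameters. The entropy on these tori is zero. There are also solutions whose Sobolev norms grow by a large factor \cite{CKSTT} and, according to the recent preprint \cite{Chen}, solutions whose norms tend to infinity. These results do not concern recurrent motion. To our knowledge, no compact invariant set of positive entropy was known for \eqref{nls}, on any torus.

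Our starting point is an idea of Eliasson, Gr\'ebert and Kuksin \cite{EGK}. In their study of the beam equation with $d\ge2$, the resonances caused by wave-vectors of equal length produce, in a rotating frame, a slow finite-dimensional hamiltonian block. This block may be \emph{hyperbolic}, although the origin is elliptic. They carry it through a KAM iteration together with infinitely many elliptic modes, using the amplitudes as parameters, and obtain linearly unstable tori. They relate these tori to the expected chaotic behaviour, but do not construct chaotic motions. We keep the finite-dimensional block nonlinear, find a horseshoe in it, and carry the horseshoe through the iteration.

\subsection{Nearly hexagonal tori}\label{s_hex}
The quadratic form $Q_0(j)=j_1^2-j_1j_2+j_2^2$ equals $1$ at the points $\pm a_k$, where
$$
a_1=(1,0),\qquad a_2=(0,1),\qquad a_3=(1,1),
$$
and is at least $3$ at all other non-zero points of $\Z^2$. For a quadratic form $Q$ close to $Q_0$ we consider the equation
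\begin{equation}\label{nlsQ}
iu_t=Q(D)u+\sigma|u|^2u,\qquad x\in\T^2,\quad D=-i\nabla .
\end{equation}
Let $k_1,k_2$ be independent wave-vectors of $\mathbf T$, so that the functions $e^{ik_l\cdot x}$ are defined on $\mathbf T$, and let $\lambda>0$. If $Q(j)=\lambda^{-2}|j_1k_1+j_2k_2|^2$ and $u$ solves \eqref{nlsQ}, then
\begin{equation}\label{embed}
\lambda\,u(\lambda^2t,\,k_1\cdot x,\,k_2\cdot x)
\end{equation}
solves \eqref{nls}.

If $d\ge2$, we can make $Q$ as close to $Q_0$ as we wish. Indeed, in a plane spanned by two wave-vectors take unit vectors $p_1,p_2$ which form the angle $2\pi/3$. Let $k_l$ be a wave-vector nearest to $\lambda p_l$. Then $Q=Q_0+O(\lambda^{-1})$.

We call $\mathbf T$ \emph{equilateral} if it has wave-vectors with $|k_1|=|k_2|=|k_1+k_2|\ne0$. In this case we can achieve $Q=Q_0$. The hexagonal two-torus is equilateral. So is $\T^d$ for $d\ge3$: take $k_1=(1,-1,0,\dots)$ and $k_2=(0,1,-1,\dots)$, the other entries being zero.

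\subsection{The equation in slow variables}\label{s_slow}
We look for solutions of \eqref{nlsQ} which are odd in $x$, and write them as
\begin{equation}\label{scale}
u(t)=\ka^{-1/2}e^{-it}v(t/\ka),\qquad \|v\|_{L^2}=1,\quad \ka\gg1 .
\end{equation}
Tori are given the Haar measure of total mass one, and $L^2$ is given the real scalar product $\langle u,v\rangle=\Re\int u\bar v$. In the slow time $\tau=t/\ka$ the equation becomes
\begin{equation}\label{slow}
iv_\tau=\nabla\cH(v),\qquad \cH(v)=\frac\ka2\big\langle (Q(D)-1)v,v\big\rangle+\frac\sigma4\int|v|^4 .
\end{equation}
On odd functions the operator $Q_0(D)-1$ is non-negative. Its kernel is
$$
\cE=\Big\{\sum_{k=1}^3b_k\varphi_k\ \Big|\ b\in\C^3\Big\},\qquad \varphi_k=\sqrt2\,\sin(a_k\cdot x).
$$
We regard the points of $\CP^2$ as circles $\{e^{i\vartheta}v\}$ in the unit sphere of $\cE$. The function $\frac\sigma4\int|v|^4$ defines on $\CP^2$ a Hamiltonian $h$ with two degrees of freedom. We call its flow the \emph{resonant system}. Let $S$ denote the shift on $\{0,1\}^\Z$.

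\begin{definition}\label{d_horse}
A horseshoe is a compact invariant set $\Lambda$ of the resonant system which contains no equilibria, lies in a level $\{h=E\}$, is hyperbolic in that level, and is coded as follows. To each $\om\in\{0,1\}^\Z$ correspond an orbit $r_\om(\theta)$ and increasing times $t_k(\om)$, $k\in\Z$, with $t_0=0$, such that

(a) $r_\om(t_k(\om)+\theta)=r_{S^k\om}(\theta)$ and $t_{k+1}(\om)-t_k(\om)=t_1(S^k\om)$;

(b) the map $(\om,\theta)\mapsto r_\om(\theta)$, $0\le\theta<t_1(\om)$, is a bijection onto $\Lambda$;

(c) if $\om_k=\om'_k$ for $|k|\le l$, then $\dist(r_\om(0),r_{\om'}(0))+|t_1(\om)-t_1(\om')|\le Ce^{-cl}$.
\end{definition}

By (c) and compactness, $c\le t_1\le C$.

\subsection{The main results}
In Section~\ref{s_res} we construct a horseshoe $\Lambda$. Our basic result says that most of it persists.

\begin{theorem}\label{t_pers}
There exist constants $C$ and $C_s$, $s\ge0$, with the following property. If $\ka_0$ is large enough and $|Q-Q_0|\le\ka_0^{-2}$, then there exist $\ka\in[\ka_0-1,\ka_0+1]$ and a closed shift-invariant set $X\subset\{0,1\}^\Z$ such that

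i) the topological entropy of $X$ is at least $\log2-C\ka_0^{-2/3}$;

ii) for each $\om\in X$ equation \eqref{slow} has a global smooth solution $v_\om$, $\|v_\om\|_{L^2}=1$, satisfying
\begin{equation}\label{shadow}
\dist_{H^s}\big(v_\om(\tau),\,r_\om(\theta_\om(\tau))\big)\le C_s\ka^{-1}\qquad\forall\,\tau\in\R,\ s\ge0 .
\end{equation}
Here $\theta_\om$ is a change of time with $\theta_\om(0)=0$ and $|\theta_\om'-1|\le C\ka^{-1}$.
\end{theorem}

This implies an answer to the question above.

\begin{theorem}\label{t_any}
Let $\mathbf T$ be any flat torus of dimension $d\ge2$, and let $\sigma=\pm1$. Then \eqref{nls} has a compact invariant set $\fK\subset C^\infty(\mathbf T)$ with $\htop(\fK)>0$. The set may be chosen with arbitrarily large entropy.
\end{theorem}

On equilateral tori there is no amplitude threshold for chaos.

\begin{theorem}\label{t_small}
Let $\mathbf T$ be equilateral, e.g. $\mathbf T=\T^d$ with $d\ge3$, and let $\sigma=\pm1$. For every small $\nu_0>0$ there exist $\nu=\nu_0+O(\nu_0^2)$ and a compact invariant set $\fK\subset C^\infty(\mathbf T)$ such that $\htop(\fK)\ge c\nu$ and
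$$
\|u\|_{L^2}^2=\nu,\qquad \|u\|_{H^s}\le C_s\sqrt\nu\qquad\forall\,u\in\fK,\ s\ge0 .
$$
The constants $c>0$ and $C_s$ do not depend on $\nu_0$.
\end{theorem}

\begin{remark}
1) The restriction $d\ge2$ cannot be dropped. On the circle every solution of the defocusing equation moves linearly on a compact torus \cite{GK}. So all ergodic measures, and hence all compact invariant sets, have zero entropy.

2) By the variational principle, $\fK$ carries an ergodic invariant measure of positive Kolmogorov--Sinai entropy. Almost every solution with respect to this measure is recurrent and bounded in all Sobolev spaces, but is not almost periodic.

3) The square torus $\T^2$ is covered by Theorem~\ref{t_any}, but it is not equilateral, and the solutions which we obtain on it are not small.
\end{remark}

Let us explain the proof. A chaotic motion has a continuous time-spectrum, so it may be in resonance with every elliptic mode, and no choice of $\ka$ alone can be expected to prevent this. We therefore select itineraries along with the parameter. At a scale $R$ we have exponentially many periodic words of length $R^{10}$. Each of them carries an analytic periodic solution, up to an error $e^{-R}$. To describe such a solution near time zero with accuracy $e^{-R}$ takes only $O(R^8)$ bits. So, at a negligible cost in entropy, we may assume that all these solutions nearly coincide near time zero, and then we may glue them in any order. For a suitable $\ka$ the glued functions can be corrected to much more accurate solutions, and the procedure is repeated.

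Several ingredients are known. Selecting orbit segments by the pigeonhole principle and concatenating them goes back to Katok \cite{Kat}. Constructions of non-hyperbolic invariant sets and measures scale by scale appear in \cite{GIKN,BBD}. Our treatment of the linearised equation follows Craig--Wayne \cite{CW} and Bourgain \cite{Bou}, and uses monotonicity of eigenvalues as in \cite{BB}. The first approximation is a form of Neishtadt's exponentially accurate averaging \cite{Nei}.
\medskip

\noindent{\bf Notation.} {\it Constants.} By $C,c$ we denote positive constants which do not depend on $\ka_0$, on $Q$, on the step of the iteration or on the words involved. We write $|Q-Q_0|=\max_{|x|=1}|Q(x)-Q_0(x)|$ and always assume that this number is small.
\smallskip

\noindent{\it Sequences.} Let $\cZ$ be the set $\Z^2\setminus\{\pm a_1,\pm a_2,\pm a_3\}$ with $j$ and $-j$ identified. As in \cite{EGK}, we put $[j-j']=\min(|j-j'|,|j+j'|)$ and $\langle j\rangle=\max(1,|j|)$. We write a sequence $y=(y_j\in\R^2,\ j\in\cZ)$ as $y=(\xi,z)$, where $\xi=y_0$. Using $\R^2=\C$ we identify $z$ with the odd function $\sum_{j\ne0}y_j\sqrt2\sin(j\cdot x)$, orthogonal to $\cE$; a representative of each pair $\pm j$ is fixed. By $J$ we denote the rotation by $\pi/2$ in each copy of $\R^2$, and by $\Pi_m$ the projection onto the modes $|j|\le m$. The operator $A$ is diagonal, with
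$$
A_0=0,\qquad A_j=Q(j)-1\quad (j\ne0).
$$
For $j\neq0$ we have $A_j\ge1$ and $c|j|^2\le A_j\le C|j|^2$.
\smallskip

\noindent{\it Norms.} For $0\le\rho\le1$ we set
$$
|y|_\rho=\sum_j|y_j|e^{\rho|j|},\qquad \|y\|_\rho=\sum_j\langle j\rangle^2|y_j|e^{\rho|j|}.
$$

\noindent{\it Holomorphic mappings.} When we complexify, each $\R^2$ becomes $\C^2$ and $J$ remains a real matrix. A holomorphic map is called real if it takes real values at real arguments.

\section{Small divisors}\label{s_div}

This section concerns linear operators on $T$-periodic functions with values in the range of $\Pi_m$, where $T,m\ge1$. The dimension of this range is at most $Cm^2$.

\subsection{Choice of the parameter}
Let $\ka$ vary in a closed interval of length at most one, and consider in $L^2$ the self-adjoint operators
$$
\cL(\ka)=-J\p_\theta+V(\theta;\ka).
$$
The matrix $V$ is real symmetric, $T$-periodic in $\theta$ and analytic in $(\theta,\ka)$.

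\begin{lemma}\label{l_weg}
Let $\|V\|,\|\p_\ka V\|\le a$, where $a\ge1$, and let $0<c_1\le1$. Assume that $\langle\p_\ka V\psi,\psi\rangle_{L^2}\ge c_1$ for each normalised eigenfunction $\psi$ of $\cL(\ka)$ whose eigenvalue lies in $[-c_1,c_1]$. Then for $0<\eps<c_1$
$$
\meas\{\ka\mid \dist(0,\operatorname{spec}\cL(\ka))\le\eps\}\le Cc_1^{-1}aTm^2\eps .
$$
\end{lemma}

\begin{proof}
The operators have compact resolvents and a common domain. By Rellich's theorem \cite[Ch.~VII]{Kato} their eigenvalues form analytic branches, with derivatives $\langle\p_\ka V\psi,\psi\rangle_{L^2}$. Inside $[-c_1,c_1]$ a branch increases with speed at least $c_1$. So it meets $[-\eps,\eps]$ on at most one interval, of length at most $2\eps/c_1$.

A branch which meets $[-\eps,\eps]$ stays in $[-2a,2a]$ for all $\ka$. The number of such branches does not exceed the number of eigenvalues of $-J\p_\theta$ in $[-3a,3a]$, and the latter is at most $CaTm^2$.
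\end{proof}

\subsection{Estimates in analytic norms}
Next we show that a bound for the inverse in $L^2$ implies a bound in a narrow complex strip. It is essential that the width of the strip does not depend on $T$.

\begin{proposition}\label{p_lin}
Fix $C_1$ and let $R$ be large enough. Put $\rho=1/(20R)$, and let $1\le\ka\le2R^3$, $m\ge R^2$. Consider
$$
\cL=-J\p_\tau+\ka A+B(\tau),
$$
where $B$ is $T$-periodic and holomorphic for $|\Im\tau|<\rho$, and $|B_{jj'}(\tau)|\le C_1e^{-\rho[j-j']}$. Assume that $\|\cL^{-1}\|_{L^2\to L^2}\le G$, where $1\le G\le e^R$. Then for $0<\rho'\le R^{-57}$ and each bounded holomorphic $T$-periodic function $f$ in the strip $|\Im\tau|<\rho'$, the function $\cL^{-1}f$ is holomorphic in that strip, and
$$
\sup_{|\Im\tau|<\rho'}\|\cL^{-1}f\|_{\rho'}\le C\,G\ka\, m^5T^{1/2}\sup_{|\Im\tau|<\rho'}|f|_{\rho'} .
$$
\end{proposition}

A \emph{site} is a pair $\mu=(k,j)$, where $k\in\{0,1,\dots\}$ and $j\in\cZ$, $|j|\le m$. We put
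$$
|\mu|=k+|j|,\qquad d(\mu,\mu')=|k-k'|+[j-j'],\qquad \Gamma=R^4 .
$$
A site is \emph{singular} if $|k-\ka A_j|\le\Gamma$, and \emph{regular} otherwise. We join two singular sites if $d(\mu,\mu')\le\Gamma$, and call the connected components \emph{clusters}. The following version of Bourgain's separation lemma \cite{Bou} is proved in Appendix~\ref{a_clust}.

\begin{lemma}\label{l_clust}
The diameter of each cluster is at most $C\Gamma^{14}$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p_lin}]
Let $E_\mu$ be the orthogonal projection in $L^2$ onto the functions which have only the $j$-th component and only time-frequencies $\alpha$ with $k\le|\alpha|<k+1$. For an operator $M$ put $M_{\mu\mu'}=E_\mu ME_{\mu'}$. Let $\tn M$ be the supremum of the row sums and column sums of the matrix
$$
e^{\rho\, d(\mu,\mu')/2}\,\|M_{\mu\mu'}\| .
$$
This is an algebra norm. By Schur's test it bounds the operator norm of $M$ in $L^2$, and also in the space with the norm
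$$
\|f\|_*^2=\sum_\mu e^{2\rho'|\mu|}\|E_\mu f\|^2_{L^2}.
$$
Conjugating $B(\tau)$ by the Fourier multiplier $e^{s\alpha}$, $|s|<\rho$, we get $B(\tau-is)$. Applying this separately to positive and negative frequencies we find that $\|B_{\mu\mu'}\|\le Ce^{-\rho\, d(\mu,\mu')}$. Hence $\tn B\le CR^3$.

The operator $\mathcal D=-J\p_\tau+\ka A$ is block-diagonal, with eigenvalues $\ka A_j\pm\alpha$. At a regular site their moduli are at least $\Gamma-1$. Let the indices r and s denote restrictions to the regular and singular sites. By the Neumann series, $\tn{\cL_{\rm rr}^{-1}}\le4/\Gamma$. The Schur complement
$$
\cM=\cL_{\rm ss}-B_{\rm sr}\cL_{\rm rr}^{-1}B_{\rm rs}
$$
acts in a finite-dimensional space and satisfies $\tn{\cM-\mathcal D_{\rm ss}}\le CR^3$. Since $\cM^{-1}=(\cL^{-1})_{\rm ss}$, we have $\|\cM^{-1}\|\le G$.

For a singular site $\mu$ let $\phi(\mu)$ be the minimum of $\rho'|\mu'|$ over the cluster of $\mu$. By Lemma~\ref{l_clust}, $\big|\phi(\mu)-\rho'|\mu|\big|\le C\rho'R^{56}\le1$. The operator $e^\phi\cM e^{-\phi}-\cM$ has non-zero blocks only between different clusters, where $d(\mu,\mu')>\Gamma$. So its norm is at most
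$$
CR^3e^{-\rho\Gamma/4}=CR^3e^{-R^3/80}\le (2G)^{-1}.
$$
It follows that $\|e^\phi\cM^{-1}e^{-\phi}\|\le2G$. That is, $\cM^{-1}$ is bounded by $CG$ with respect to $\|\cdot\|_*$. The norms $\tn{\cL_{\rm rr}^{-1}B_{\rm rs}}$ and $\tn{B_{\rm sr}\cL_{\rm rr}^{-1}}$ are at most one. So the formula for the inverse of a block matrix shows that $g=\cL^{-1}f$ satisfies $\|g\|_*\le CG\|f\|_*$. By the equation, also $\|\p_\tau g\|_*\le CG\ka m^2\|f\|_*$.

Up to an absolute factor, $\|f\|_*$ is the supremum over $|s|<\rho'$ of the $L^2$-norms of $(e^{\rho'|j|}f_j)_j$ over a period of the line $\Im\tau=s$. So $\|f\|_*\le CT^{1/2}\sup|f|_{\rho'}$. By the Sobolev inequality on these lines and the Cauchy--Schwarz inequality in $j$,
$$
\sup\|g\|_{\rho'}\le Cm^3\big(\|g\|_*+\|\p_\tau g\|_*\big).
$$
This proves the assertion.
\end{proof}

\section{The resonant system}\label{s_res}

\subsection{Three standing waves}
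The vectors $a_1,a_2,a_3$ are distinct modulo $2$. So the only non-zero integrals of products of four functions $\varphi_k$ are $\int\varphi_k^4=3/2$ and $\int\varphi_k^2\varphi_l^2=1$, $k\ne l$. Therefore
$$
\int\Big|\sum b_k\varphi_k\Big|^4=2|b|^4+H_*(b),\qquad H_*(b)=\Big|\sum b_k^2\Big|^2-\frac32\sum|b_k|^4 .
$$
Up to the time factor $\sigma/2$, the resonant system is the projection to $\CP^2$ of the system
\begin{equation}\label{toy}
i\dot b_k=\frac{\p H_*}{\p\bar b_k}=-|b_k|^2b_k+2\bar b_k\sum_{l\ne k}b_l^2,\qquad |b|=1 .
\end{equation}
This is the toy model of \cite{CKSTT}, closed up to a ring of three sites. The time factor, whatever its sign, does not affect the existence of a horseshoe.

\begin{proposition}\label{p_horse}
The resonant system has a horseshoe $\Lambda$ which does not meet a certain complex line in $\CP^2$.
\end{proposition}

The horseshoe lies near a network of transverse connections, which we now describe. The passage from the network to the horseshoe is made in Appendix~\ref{a_horse}.

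\subsection{Transverse connections}
System \eqref{toy} commutes with permutations of the $b_k$ and with changes of their signs. The basis vectors $e_1,e_2,e_3$ define equilibria in the level $H_*=-1/2$. Near $e_3$ we normalise $b_3>0$ and put
$$
s_l=\sqrt3\,\Re b_l+\Im b_l,\qquad u_l=\sqrt3\,\Re b_l-\Im b_l,\qquad l=1,2 .
$$
Up to terms of higher order,
\begin{equation}\label{saddle}
H_*+\tfrac12=s\cdot u,\qquad \dot s=-\sqrt3\,s,\qquad \dot u=\sqrt3\,u .
\end{equation}
Four invariant complex lines pass through $e_3$, namely $b_1=0$, $b_2=0$ and $b_1=\pm b_2$. They contain eight outgoing separatrices, tangent to the rays of the $u$-plane whose angles are multiples of $\pi/4$. They also contain eight incoming separatrices, tangent to the same rays of the $s$-plane. The picture at $e_1$ and $e_2$ is the same.

\begin{lemma}\label{l_trans}
Each of the $24$ outgoing separatrices is also one of the incoming separatrices. Along it the unstable and stable manifolds of the corresponding equilibria intersect transversally in the level $H_*=-1/2$.
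\end{lemma}

\begin{proof}
By symmetry it suffices to consider the lines $b_3=0$ and $b_1=b_2$. A vector tangent to both manifolds defines a solution of the variational equation which decays as $t\to\pm\infty$. We will show that its component normal to the line vanishes. Then the vector is tangent to the line and to the level, so it is proportional to the velocity. This is the required transversality.

In both cases, after multiplication by a factor of modulus one, the normal component $W=X+iY$ satisfies an equation $i\dot W=\alpha W+\beta\bar W$ with real $\alpha$. Hence
\begin{equation}\label{XY}
\begin{split}
\dot Y&=-(\alpha+\Re\beta)X-(\Im\beta)Y,\\
\tfrac d{dt}(XY)&=-(\Re\beta+\alpha)X^2-(\Re\beta-\alpha)Y^2 .
\end{split}
\end{equation}

\noindent{\it Case 1: the line $b_3=0$.} Put $p=|b_1|^2$, $q=1-p$ and $\psi=2\arg(b_2/b_1)$. Then
$$
H_*+\tfrac12=pq(1+2\cos\psi),\qquad \dot p=4pq\sin\psi .
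$$
So on the separatrices $\psi=\pm2\pi/3$ and $\dot p=\pm2\sqrt3\,pq$. They join $e_1$ and $e_2$, and are the ``sliders'' of \cite{CKSTT}. On them $\frac d{dt}\arg b_1=p-2q\cos\psi=1$.

The normal equation is $i\,\delta\dot b_3=2(b_1^2+b_2^2)\overline{\delta b_3}$. Writing $\delta b_3=e^{i(\arg b_1+\psi/4)}W$ we find
$$
\alpha=1,\qquad \beta=2(pe^{-i\psi/2}+qe^{i\psi/2})=1\pm i\sqrt3\,(q-p).
$$
Thus $\frac d{dt}(XY)=-2X^2$, and a decaying solution has $X\equiv0$. Since $\Im\beta=\frac12\frac d{dt}\log(pq)$, it follows that $Y={\rm const}\,(pq)^{-1/2}$. So $Y\equiv0$.
\smallskip

\noindent{\it Case 2: the line $b_1=b_2$.} Put $p=2|b_1|^2$, $q=1-p$ and $\psi=2\arg(b_1/b_3)$. Then
$$
H_*+\tfrac12=p\,(1-p/4+2q\cos\psi).
$$
Away from $e_3$ the level is given by $\cos\psi=-(4-p)/(8q)$. On it
$$
0<p\le 4/7,\qquad \cos\psi<-1/2 .
$$
Here $\p_\psi H_*\ne0$ except when $p=4/7$, $\psi=\pi$, and there $\p_pH_*=1$. So $e_3$ is the only equilibrium in this compact curve, and the separatrices are homoclinic loops.

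The normal component $\delta=\delta b_1-\delta b_2$ satisfies $i\dot\delta=-3p\,\delta+(b_1^2+2b_3^2)\bar\delta$. Also $\frac d{dt}\arg b_3=q-2p\cos\psi$. Writing $\delta=e^{i\arg b_3}W$ we get
$$
\alpha=q-3p-2p\cos\psi,\qquad \beta=2q+\tfrac12pe^{i\psi}.
$$
Therefore
\begin{align*}
\Re\beta-\alpha&=q+3p+\tfrac52p\cos\psi>0,\\
\Re\beta+\alpha&=3-6p-\tfrac32p\cos\psi>3-\tfrac{21}4p\ge0 .
\end{align*}
By \eqref{XY}, a solution which decays at both ends vanishes.
\end{proof}

\section{The normal form}\label{s_nf}

Now we fix $\Lambda\subset\{h=E\}$ as in Proposition~\ref{p_horse}. We remove the two symmetries of \eqref{slow}, the rotation of the phase and the shift of time. The result is a hamiltonian system driven by the flow on $\Lambda$.

\subsection{Removing the phase}
By Proposition~\ref{p_horse} there is a unit vector $e\in\cE$ which is not Hermitian-orthogonal to any point of $\Lambda$. We identify its Hermitian complement in $\cE$ with $\C^2=\R^4$. Odd functions of unit norm near $\Lambda$ may be written as
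$$
v=e^{i\vartheta}(\varrho e+\zeta+z),\qquad \zeta\in\R^4,\quad z\perp\cE,\quad \varrho=(1-|\zeta|^2-\|z\|_{L^2}^2)^{1/2}.
$$
In these variables \eqref{slow} is equivalent to the system
\begin{equation}\label{red}
J\p_\tau(\zeta,z)=\nabla H(\zeta,z),\qquad H(\zeta,z)=\cH(\varrho e+\zeta+z),
\end{equation}
together with the quadrature $\vartheta_\tau=-\varrho^{-1}\langle\nabla\cH(\varrho e+\zeta+z),e\rangle$. The variable $\zeta$ is a symplectic chart on $\CP^2$, so from now on $\Lambda\subset\R^4$.

Expanding $\cH$ we see that
$$
H=P_0+\cG(\zeta,P_1,\dots,P_{l_*}),
$$
where
$$
P_0=\frac\ka2\langle Az,z\rangle,\quad P_l=\ka(Q(a_l)-1)\ \ (l=1,2,3),\quad P_l=\int p_l(x,z(x))\,dx\ \ (l\ge4).
$$
Each $p_l$ is a polynomial in $z\in\R^2$ without constant term, whose coefficients are trigonometric polynomials in $x$. One of the $P_l$ is $\|z\|^2_{L^2}$. The function $\cG$ is analytic near $\Lambda\times\{0\}$ and does not depend on $\ka$ or $Q$, and $\cG(\zeta,0)=h(\zeta)$. We write $P=(P_0,\dots,P_{l_*})$.

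\subsection{Removing the energy}
For $r$ near $\Lambda$ write $\nabla h(r)=g=(g_1,g_2)\in\C^2$, and put
$$
\bn(r)=\frac g{|g|^2},\qquad \Phi(r)\xi=\xi\,\frac{(-\bar g_2,\bar g_1)}{|g|},\qquad \xi\in\C=\R^2 .
$$
The map $\Phi(r)$ is a symplectic isometry onto the plane orthogonal to $g$ and $Jg$. We substitute
$$
\zeta=r+\hat\zeta,\qquad \hat\zeta=I\bn(r)+\Phi(r)\xi,
$$
where $I=I(r,\xi,P)$ is the small solution of the equation $H=E$. It exists by the implicit function theorem, since $\langle\nabla h,\bn\rangle=1$. Let a dot denote the derivative along the vector field $-J\nabla h(r)$. We define
\begin{align*}
\cK(r,\xi,P)&=-I-\tfrac12\big\langle J(I\dot\bn+\dot\Phi\xi),\hat\zeta\big\rangle,\\
K(r,y;\ka)&=\cK(r,\xi,P(z;\ka)),\qquad y=(\xi,z).
\end{align*}

The function $\cK$ is holomorphic and bounded in a fixed complex neighbourhood of $\Lambda\times\{0\}\times\{0\}$. We fix $\rho_*\in(0,1]$ so small that all orbits $r(\theta)$ in $\Lambda$ extend to the strip $|\Im\theta|<\rho_*$ and stay well inside this neighbourhood. On such an orbit, at $\xi=0$, $P=0$, we have $I=0$, $\nabla_\xi I=0$ and $\p I/\p P_0=-1$. So
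\begin{equation}\label{jet}
\nabla_\xi\cK(r(\theta),0,0)=0,\qquad \p_{P_0}\cK(r(\theta),0,0)=1 .
\end{equation}
Below $\nabla$ stands for the gradient in $y$, and a prime for $d/d\theta$.

\begin{lemma}\label{l_red}
Let $r(\theta)$ be an orbit in $\Lambda$. Let $\ka$ be real and large, and $|Q-Q_0|\le C\ka^{-2}$. Suppose that $y(\theta)$, $\theta\in\R$, is a real curve, $C^1$ with values in every Sobolev space, such that $\|y\|_0\le C/\ka$ and
\begin{equation}\label{driven}
Jy'=\nabla K(r(\theta),y;\ka).
\end{equation}
Then $|\hat\zeta|=O(1/\ka)$, and the curve $(r+\hat\zeta,z)$ solves \eqref{red} after a change of time with $d\tau/d\theta=1+O(1/\ka)$.
\end{lemma}

\begin{proof}
We have $|P|=O(1/\ka)$, which gives the first claim. The variables $(\theta,\xi,z)$ are local coordinates on the level $\{H=E\}$. Let us restrict to this level the form $\frac12\langle Jd\zeta,\zeta\rangle+\frac12\langle Jdz,z\rangle$. Modulo closed forms its first term equals
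$$
\langle Jr',\hat\zeta\rangle\,d\theta+\tfrac12\langle Jd\hat\zeta,\hat\zeta\rangle .
$$
Here $\langle Jr',\hat\zeta\rangle=\langle\nabla h,\hat\zeta\rangle=I$. The vector $J\bn$ is orthogonal to $\hat\zeta$, and $\langle J\Phi\,d\xi,\hat\zeta\rangle=\langle Jd\xi,\xi\rangle$. So modulo closed forms the restriction equals $\frac12\langle Jdy,y\rangle-K\,d\theta$.

Equation \eqref{driven} therefore says that the velocity of the curve $(\zeta,z)$ is skew-orthogonal to the level. Hence this velocity is a multiple of $-J\nabla H$. To find the multiplier, take the scalar products of both vectors with $r'$. As $r'$ is orthogonal to $\bn$ and to the range of $\Phi$, both products equal $|r'|^2+O(1/\ka)$.
\end{proof}

The same computation with $z=0$, $P=0$ shows that the equation $J\xi'=\nabla_\xi\cK(r(\theta),\xi,0)$ describes the orbits of $h$ in the level $E$ near $r(\theta)$, through their intersections with transversal discs. Put $K_0(r)=\nabla^2_\xi\cK(r,0,0)$ and
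$$
\cL_0=-J\p_\theta+K_0(r(\theta)).
$$
Since $\Lambda$ is hyperbolic, $\cL_0$ has a Green function bounded by $Ce^{-c|\theta-\theta_1|}$, uniformly over the orbits in $\Lambda$. Thus for each periodic orbit, on functions of the same period,
\begin{equation}\label{hyp}
\|\cL_0^{-1}\|\le C\quad\text{in $L^2$ and in the sup-norm over $|\Im\theta|<\rho_*$.}
\end{equation}
The bound in the strip follows from that on the real line by Gronwall's inequality in the imaginary direction.

\subsection{Estimates for the Hamiltonian}
Differentiating $K$ we get
\begin{equation}\label{grad}
\nabla K=N\ka Ay+f,\qquad N=\p_{P_0}\cK,\qquad f=\Big(\nabla_\xi\cK,\ \sum_{l\ge4}\p_{P_l}\cK\,\nabla_zP_l\Big).
\end{equation}

\begin{lemma}\label{l_est}
Fix $C_*$ and let $\ka_0$ be large enough. Assume that
$$
|Q-Q_0|\le\ka_0^{-2},\qquad |\ka-\ka_0|<\ka_0/2,\qquad \|y\|_\rho\le C_*/\ka_0,\qquad 0\le\rho\le1,
$$
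where $\ka$ and $y$ may be complex. Let $r=r(\theta)$, $|\Im\theta|<\rho_*$, for an orbit in $\Lambda$. Then the following holds, with constants $C$ depending on $C_*$.

i) $|P|+|N-1|\le C/\ka_0$, and $|f|_\rho$ is bounded by a constant independent of $C_*$. The differentials in $y$ of $P$, $N$ and $f$ are bounded by $C$. Here and in ii) we measure $y$ in the norm $\|\cdot\|_\rho$, and $f$, $\nabla K$ in the norm $|\cdot|_\rho$.

ii) The first and second differentials of $\nabla K$ in $y$ are bounded by $C\ka_0^2$, and its Lipschitz constant in $r$ is bounded by $C$.

iii) $\nabla^2K=N\ka A+B$, where $\|B\|_{\ell^2\to\ell^2}\le C$ and $|B_{jj'}|\le Ce^{-\rho[j-j']}$.

iv) If $y$ depends on $\ka$ and $\|\p_\ka y\|_0\le C_*\ka_0^{-2}$, then
$$
\Big|\frac d{d\ka}(N\ka)-1\Big|+\Big\|\frac{dB}{d\ka}\Big\|_{\ell^2\to\ell^2}\le \frac C{\ka_0}.
$$
\end{lemma}

\begin{proof}
Fourier series with the norm $\sum|\hat g_j|e^{\rho|j|}$ form a Banach algebra, and $|\ka Az|_\rho\le C$. Together with \eqref{jet} this gives i). The map $\nabla K$ is holomorphic and bounded by $C$ when $\|y\|_\rho<2C_*/\ka_0$ and $r$ lies in a fixed complex neighbourhood of $\Lambda$. So ii) follows from the Cauchy estimates.

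The operator $B$ is a finite linear combination of operators of two kinds, with first and second derivatives of $\cK$ as coefficients. Those of the first kind are $\nabla_z^2P_l$, $l\ge4$. They are compressions of multiplications by matrix functions which are bounded in the algebra above. Those of the second kind have the form $g\otimes g'$, where $g,g'$ are among the vectors $\ka Az$, $\nabla_zP_l$ ($l\ge4$) and the basis vectors of the $\xi$-plane. All these vectors satisfy $|g|_\rho\le C$. This proves iii).

Under the assumption of iv), the derivatives in $\ka$ of $\xi$, $z$ and $P$ are $O(\ka_0^{-2})$. In particular, $dP_0/d\ka=\frac12\langle Az,z\rangle+\ka\langle Az,\p_\ka z\rangle=O(\ka_0^{-2})$. Hence the derivatives of $N$ and of the coefficients above are $O(\ka_0^{-2})$. Finally, $|\frac d{d\ka}(\ka Az)|_0\le C/\ka_0$. This gives iv).
\end{proof}

\section{KAM for the horseshoe}\label{s_kam}

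\subsection{The iterative statement}
Let $\ka_0$ be large and $|Q-Q_0|\le\ka_0^{-2}$. We define
$$
R_0=\lceil\ka_0^{1/3}\rceil,\qquad R_{n+1}=R_n^{60},\qquad L_n=R_n^{10},\qquad \delta_n=R_n^{-60}.
$$
Note that $\ka_0\le R_n^3$ for all $n$. We identify a word $w\in\{0,1\}^L$ with its periodic extension. The orbit $r_w$ has the period $T_w=t_L(w)\in[cL,CL]$. Put
$$
F_w(y)=-Jy'+\nabla K(r_w(\theta),y;\ka).
$$

\begin{proposition}\label{p_iter}
There is a constant $C_0$ with the following property. If $\ka_0$ is large enough, then for each $n\ge0$ there exist a real number $\ka_n$, equal to $\ka_0$ for $n=0$, a set of words $\cW_n\subset\{0,1\}^{L_n}$, and real holomorphic functions $y_w(\theta;\ka)$, $w\in\cW_n$. These functions are $T_w$-periodic in $\theta$ and are defined for
$$
|\Im\theta|<1/R_n,\qquad |\ka-\ka_n|<\delta_n .
$$
In this domain
\begin{gather}
\|y_w\|_{1/R_n}\le(2-2^{-n})\frac{C_0}{\ka_0},\qquad \|\p_\ka y_w\|_{1/R_n}\le(2-2^{-n})\frac{C_0}{\ka_0^2},\label{H1}\\
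|F_w(y_w)|_{1/R_n}\le e^{-R_n}.\label{H2}
\end{gather}
Moreover,

i) $\cW_0=\{0,1\}^{L_0}$, and $\|y_w\|_1\le C_0/\ka_0$ for $w\in\cW_0$;

ii) $|\ka_{n+1}-\ka_n|\le\delta_n/4$, and
$$
L_{n+1}^{-1}\log|\cW_{n+1}|\ge L_n^{-1}\log|\cW_n|-CR_n^{-2};
$$

iii) for each $W\in\cW_{n+1}$ and $\theta\in\R$ there exist $w\in\cW_n$ and $\theta_1\in\R$ such that
$$
\|y_W(\theta;\ka)-y_w(\theta_1;\ka)\|_{1/R_{n+1}}\le2e^{-R_n/2}\qquad\text{if } |\ka-\ka_{n+1}|<\delta_{n+1}.
$$
\end{proposition}

The proof occupies the next two subsections.

\subsection{The first approximation}
Let $w\in\{0,1\}^{L_0}$. Take a real even Schwartz function $\chi_1$ whose Fourier transform equals $1$ on $[-1,1]$, and put $\chi(\theta)=\sqrt{\ka_0}\,\chi_1(\sqrt{\ka_0}\,\theta)$. In the equation $F_w(y)=0$ we replace $z'$ by $\chi'*z$. By \eqref{grad}, the new equation says that $y=(\xi,z)$ is a fixed point of the map $(\xi,z)\mapsto(\tilde\xi,\tilde z)$, where
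$$
\tilde\xi=-\cL_0^{-1}\big(\nabla_\xi\cK-K_0\xi\big),\qquad \tilde z=(N\ka A)^{-1}\big(J\chi'*z-f_z\big),
$$
and $f_z$ is the $z$-component of $f$. We consider this map on real holomorphic $T_w$-periodic functions in the domain $|\Im\theta|<\rho_*$, $|\ka-\ka_0|<\ka_0/2$, which satisfy
$$
\sup\|z\|_1\le C'/\ka_0,\qquad \sup|\xi|\le C''/\ka_0 .
$$

We have $\|\chi'\|_{L^1}\le C\sqrt{\ka_0}$. So by Lemma~\ref{l_est}\,i), for large $\ka_0$ the number $\ka_0\|\tilde z\|_1$ is bounded by a constant independent of $C'$ and $C''$. We take this constant for $C'$. By \eqref{jet}, $\nabla_\xi\cK-K_0\xi=O(|\xi|^2+|P|)$, and the bound for $P$ depends only on $C'$. So by \eqref{hyp} we can choose $C''$ such that the set above is mapped into itself.

The Lipschitz constant of $\tilde z$ is $O(\ka_0^{-1/2})$. That of $\tilde\xi$ is $O(\ka_0^{-1})$ with respect to $\xi$ and $O(1)$ with respect to $z$. Hence the map is a contraction in the norm $\sup|\xi|+\ka_0^{1/4}\sup\|z\|_1$. Let $y_w$ be its fixed point. By the Cauchy estimate in $\ka$, assertion i) and \eqref{H1} with $n=0$ hold for a suitable $C_0$.

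Finally, $F_w(y_w)=(0,J(\chi*z-z)')$ contains only time-frequencies of modulus at least $\sqrt{\ka_0}$. Summing its Fourier series for $|\Im\theta|<\rho_*/2$ we get
$$
|F_w(y_w)|_1\le CT_w\,e^{-\rho_*\sqrt{\ka_0}/3}\le e^{-R_0}.
$$

\subsection{The inductive step}
Assume that the objects with index $n$ have been constructed. We abbreviate
$$
R=R_n,\quad R_+=R_{n+1},\quad L=L_n,\quad M=L_{n+1}/L,\quad m=R_+^2,\quad \Pi=\Pi_m .
$$
Then $\delta_n=R_+^{-1}$. We use Lemma~\ref{l_est} with $C_*=3C_0$. Each smallness condition below holds for all $n$ at once if $\ka_0$ is large.
\medskip

\noindent{\it Step 1: selection of words.} We claim that there is a set $\cW'\subset\cW_n$ with
\begin{equation}\label{count}
|\cW'|\ge e^{-CR^8}|\cW_n|
\end{equation}
such that any $w,w'\in\cW'$ have the same first $R^2$ and the same last $R^2$ letters, and satisfy
\begin{equation}\label{close}
\|y_w-y_{w'}\|_{1/(2R)}\le e^{-R}\quad\text{for}\quad |\Re\theta|\le2,\ \ |\Im\theta|\le\frac1{4R},\ \ |\ka-\ka_n|\le\frac{\delta_n}2 .
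\end{equation}

To see this, cover the rectangle in \eqref{close} by $CR$ discs of radius $1/(2R)$ with real centres $\theta_0$. On each disc expand the components of $y_w$ in powers of $R(\theta-\theta_0)$ and $(\ka-\ka_n)/\delta_n$. Both variables have modulus at most $1/2$. By \eqref{H1} all Taylor coefficients are bounded by one in the norm $\|\cdot\|_{1/R}$. So, with an error less than $e^{-R}/4$ in the norm $\|\cdot\|_{1/(2R)}$, we may keep only the degrees $\le CR$ and the modes $|j|\le CR^2$.

For all discs together this leaves at most $CR\cdot R^2\cdot R^4=CR^7$ bounded coefficients. It suffices to know each of them up to $e^{-CR}$. Together with the $2R^2$ letters, this splits $\cW_n$ into at most $e^{CR^8}$ classes, in each of which \eqref{close} holds. We take the largest class for $\cW'$.
\medskip

\noindent{\it Step 2: gluing.} Let $W=w_0\dots w_{M-1}$ be any concatenation of words from $\cW'$. We extend the sequence $w_l$ periodically to $l\in\Z$ and put $s_l=t_{lL}(W)$. The sequences $S^{lL}W$ and $w_l$ agree at the positions $-R^2\le k<L+R^2$. Since $CLe^{-cR^2}\le e^{-2R}$, Definition~\ref{d_horse} implies that
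\begin{equation}\label{rclose}
|s_{l+1}-s_l-T_{w_l}|\le e^{-2R},\qquad |r_W(\theta)-r_{w_l}(\theta-s_l)|\le e^{-2R}
\end{equation}
for $s_l-1\le\Re\theta\le s_{l+1}+1$, $|\Im\theta|<\rho_*$.

Put $y^l(\theta)=y_{w_l}(\theta-s_l)$. In this step $|\ka-\ka_n|\le\delta_n/2$ and $|\Im\theta|\le1/(4R)$. By \eqref{close}, \eqref{rclose} and the Cauchy estimate for $y_w'$,
\begin{equation}\label{match}
\|y^{l}-y^{l-1}\|_{1/(2R)}\le2e^{-R}\qquad\text{if } |\Re\theta-s_l|\le1 .
\end{equation}
The holomorphic functions
$$
\phi_l(\theta)=\tfrac12\tanh R(\theta-s_l)-\tfrac12\tanh R(\theta-s_{l+1})
$$
sum to one and satisfy $|\phi_l|\le C\exp\big(-2R\dist(\Re\theta,[s_l,s_{l+1}])\big)$. We define the real holomorphic $T_W$-periodic function
$$
\tilde y=\sum_{l\in\Z}\phi_l\,y^l .
$$
Writing $\tilde y-y^l=\sum_k\phi_k(y^k-y^l)$ and using \eqref{match}, we see that
\begin{equation}\label{glue}
\|\tilde y-y^l\|_{1/(2R)}\le Ce^{-R}\qquad\text{if } s_l-\tfrac12\le\Re\theta\le s_{l+1}+\tfrac12 .
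\end{equation}
We compare $F_W(\tilde y)$ with the shift of $F_{w_l}(y_{w_l})$ by means of \eqref{rclose}, \eqref{glue}, the Cauchy estimate and Lemma~\ref{l_est}\,ii). Since $\ka_0^2\le R^6$, we obtain from \eqref{H2} that
\begin{equation}\label{err}
|F_W(\tilde y)|_{1/(2R)}\le CR^6e^{-R}\qquad\text{for } |\Im\theta|\le\frac1{8R}.
\end{equation}
\smallskip

\noindent{\it Step 3: choice of $\ka_{n+1}$.} For real $\ka$ with $|\ka-\ka_n|\le\delta_n/4$ consider, on $T_W$-periodic functions, the operator
$$
\cL_W(\ka)=-J\p_\theta+V,\qquad V=\Pi\,\nabla^2K\big(r_W(\theta),\tilde y(\theta;\ka);\ka\big)\,\Pi .
$$
By \eqref{H1}, \eqref{glue} and the Cauchy estimate, $\|\tilde y\|_0\le3C_0/\ka_0$ and $\|\p_\ka\tilde y\|_0\le3C_0/\ka_0^2$. So all assertions of Lemma~\ref{l_est} apply. In particular $\|V\|,\|\p_\ka V\|\le a:=C\ka_0m^2$.

Let $\psi=(\psi_\xi,\psi_z)$ be a normalised eigenfunction with an eigenvalue $\lambda$. The $\xi$-component of the eigenvalue equation reads
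$$
\big(\cL_0+O(\ka_0^{-1})-\lambda\big)\psi_\xi=-B_{\xi z}\psi_z .
$$
If $|\lambda|$ is less than a small constant, then \eqref{hyp} gives $\|\psi_\xi\|_{L^2}\le C\|\psi_z\|_{L^2}$, so $\|\psi_z\|_{L^2}\ge c$. Since $A_j\ge1$ for $j\ne0$, Lemma~\ref{l_est}\,iv) implies that
\begin{equation}\label{posit}
\langle\p_\ka V\psi,\psi\rangle_{L^2}\ge\tfrac12\|\psi_z\|_{L^2}^2-C\ka_0^{-1}\ge c_1>0 .
\end{equation}

We apply Lemma~\ref{l_weg} with $\eps=2R_+^{-21}$. As $T_W\le CR_+^{10}$, the exceptional set has measure at most $C\ka_0R_+^{-3}<\delta_n/4$. So at some point of our interval the spectrum is at distance at least $2R_+^{-21}$ from zero. Fix in the interval an $R_+^{-26}$-dense set, independent of $W$, with at most $R_+^{26}$ points. Since $aR_+^{-26}\le R_+^{-21}$, at one of these points
\begin{equation}\label{inv}
\|\cL_W(\ka)^{-1}\|_{L^2\to L^2}\le R_+^{21}.
\end{equation}

Let $\ka_{n+1}$ be the point of this finite set at which \eqref{inv} holds for the largest number of concatenations $W$. Let $\cW_{n+1}$ be the set of these $W$. Then $|\cW_{n+1}|\ge R_+^{-26}|\cW'|^M$. Together with \eqref{count} this proves ii).
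\medskip

\noindent{\it Step 4: the correction.} Let $W\in\cW_{n+1}$. Denote by $N_+(\theta)$, $B_+(\theta)$ and $\nabla^2K_+(\theta)$ the values of $N$, $B$ and $\nabla^2K$ along $\tilde y$ at $\ka=\ka_{n+1}$. To make the coefficient of $A$ constant, we pass to the time
$$
\tau(\theta)=\int_0^\theta N_+ .
$$
The function $N_+$ is real holomorphic and $N_+=1+O(\ka_0^{-1})$. So $\tau$ maps the strip $|\Im\theta|<1/(8R)$ biholomorphically onto a domain which contains the strip $|\Im\tau|<1/(20R)$. It maps the strip $|\Im\theta|<1/R_+$ into the strip $|\Im\tau|<\rho':=2/R_+$. The new period is at most $2T_W$.

In the new time,
$$
\cL:=N_+^{-1}\cL_W(\ka_{n+1})=-J\p_\tau+\ka_{n+1}A+N_+^{-1}\Pi B_+\Pi .
$$
By \eqref{inv} and Lemma~\ref{l_est}\,iii), Proposition~\ref{p_lin} applies with $G=CR_+^{21}$. Since $C\ka_0R_+^{21+10+5}\le R_+^{37}$, it gives
\begin{equation}\label{inv2}
\sup_{|\Im\tau|<\rho'}\|\cL^{-1}g\|_{\rho'}\le R_+^{37}\sup_{|\Im\tau|<\rho'}|g|_{\rho'} .
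\end{equation}

We look for $\hat y=\Pi\hat y$ such that $\Pi F_W(\tilde y+\hat y)=0$. This equation may be written as
\begin{equation}\label{fix}
\hat y=-\cL^{-1}N_+^{-1}\Pi\Big[F_W(\tilde y)+\nabla K(r_W,\tilde y+\hat y;\ka)-\nabla K(r_W,\tilde y;\ka)-\nabla^2K_+\,\hat y\Big].
\end{equation}
We consider it on real holomorphic periodic functions in the domain
$$
|\Im\tau|<\rho',\qquad |\ka-\ka_{n+1}|<2\delta_{n+1},
$$
with $\sup\|\hat y\|_{\rho'}\le e^{-R/2}$. By Lemma~\ref{l_est}\,ii) and the Cauchy estimate in $\ka$, the Lipschitz constant of the square bracket with respect to $\hat y$ is at most
$$
C\ka_0^2\big(e^{-R/2}+\delta_{n+1}/\delta_n\big)\le R_+^{-58}.
$$
By \eqref{err} and \eqref{inv2}, at $\hat y=0$ the norm of the right-hand side of \eqref{fix} is at most $CR_+^{38}e^{-R}\le\frac12e^{-R/2}$. So \eqref{fix} is a fixed-point equation for a contraction, and has a solution $\hat y$. We return to the variable $\theta$ and put $y_W=\tilde y+\hat y$.

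By \eqref{glue}, $\|y_W-y^l\|_{\rho'}\le2e^{-R/2}$ for $s_l\le\Re\theta\le s_{l+1}$. This proves iii). For $|\ka-\ka_{n+1}|<\delta_{n+1}$ the $\ka$-derivative of this difference is at most $2R_+^{60}e^{-R/2}$. Both bounds are smaller than $2^{-n-1}C_0\ka_0^{-2}$, so \eqref{H1} holds for $n+1$.

Finally, since $\Pi F_W(y_W)=0$ and $(1-\Pi)\hat y'=0$,
$$
F_W(y_W)=(1-\Pi)\big[F_W(\tilde y)+\nabla K(r_W,\tilde y+\hat y;\ka)-\nabla K(r_W,\tilde y;\ka)\big].
$$
The $|\cdot|_{\rho'}$-norm of the bracket is less than one. So
$$
|F_W(y_W)|_{1/R_+}\le e^{-m/R_+}=e^{-R_+}.
$$
This is \eqref{H2} for $n+1$. Proposition~\ref{p_iter} is proved. \qed

\subsection{Proof of Theorem \ref{t_pers}}
Let $\ka=\lim\ka_n$. By assertion ii) of Proposition~\ref{p_iter}, $|\ka-\ka_n|<\delta_n$ for all $n$. From now on all functions $y_w$ are taken at this $\ka$. By i) and iii), for each $s\ge0$, all real $\theta$ and all $w\in\bigcup_n\cW_n$ we have
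\begin{equation}\label{unif}
\sum_j\langle j\rangle^s|y_{w,j}(\theta)|\le\frac{C_s}{\ka_0}+C_s\sum_{n\ge0}R_{n+1}^se^{-R_n/2}\le\frac{C_s'}{\ka_0}.
\end{equation}
By \eqref{H2}, the derivatives $y_w'$ are uniformly bounded in the norm $|\cdot|_0$.

Let $X_n$ be the closure of the set of all shifts of the periodic sequences $w\in\bigcup_{l\ge n}\cW_l$, and let $X=\bigcap_nX_n$. By i) and ii), the entropy of $X_n$ is at least $h_*:=\log2-CR_0^{-2}$. By subadditivity, for every $k$ at least $e^{kh_*}$ words of length $k$ occur in $X_n$. The sets $X_n$ are compact and decrease, so for fixed $k$ and large $n$ the same words of length $k$ occur in $X_n$ and in $X$. This proves assertion i) of the theorem.

Any $\om\in X$ is the limit of a sequence $S^{k_l}w_l$, where $w_l\in\cW_{n_l}$ and $n_l\to\infty$. The orbits $r_{w_l}(t_{k_l}(w_l)+\cdot)$ converge locally uniformly to $r_\om$. By \eqref{unif} and the Arzel\`a--Ascoli theorem, a subsequence of $y_{w_l}(t_{k_l}(w_l)+\cdot)$ converges, locally uniformly in every Sobolev space, to a curve $y$ which satisfies \eqref{unif}. By \eqref{H2}, $y$ solves the integral form of \eqref{driven} with $r=r_\om$. Hence it is $C^1$ with values in every Sobolev space.

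Lemma~\ref{l_red} and the quadrature for $\vartheta$ now give a solution $v_\om$ of \eqref{slow}. We normalise the change of time by $\theta_\om(0)=0$. Estimate \eqref{shadow} follows from \eqref{unif} and the bound for $\hat\zeta$. \qed

\subsection{Proofs of Theorems \ref{t_any} and \ref{t_small}}
In the setting of Theorem~\ref{t_pers}, let $\fK_0$ be the closure in $C^\infty(\T^2)$ of the set
$$
\{e^{i\vartheta}v_\om(\tau)\mid \om\in X,\ \vartheta,\tau\in\R\}.
$$
It is bounded in every Sobolev space, so it is compact, and all Sobolev norms define the same topology on it. Equation \eqref{slow} is locally well posed in $H^2$, with an existence time which is uniform on bounded sets. So $\fK_0$ is invariant and the flow on it is continuous. We claim that the entropy of this flow is at least $c>0$, uniformly for large $\ka_0$.

Consider a figure eight, formed by two oriented circles of length one, labelled $0$ and $1$. We map $\Lambda$ to it by sending $r_\om(\theta)$, $0\le\theta\le t_1(\om)$, to the point $\theta/t_1(\om)$ of the circle $\om_0$. By Definition~\ref{d_horse} this map is continuous. Choose $\eps_0>0$ such that any two points of $\Lambda$ whose circles are at $L^2$-distance at most $2\eps_0$ have images at distance less than $1/4$.

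Let $C_2=2\max t_1$, and suppose that
$$
\|v_\om(\tau)-v_{\om'}(\tau)\|_{L^2}\le\eps_0\qquad\text{for } 0\le\tau\le C_2k .
$$
By \eqref{shadow}, for large $\ka_0$ the images of $r_\om(\theta_\om(\tau))$ and $r_{\om'}(\theta_{\om'}(\tau))$ stay at distance less than $1/4$. We lift these two paths to the universal cover of the figure eight, starting from the same vertex. By continuity the lifts also stay at distance less than $1/4$. The cover is a tree, and the lifts run along the rays which spell $\om_0\om_1\dots$ and $\om'_0\om'_1\dots$. Each lift traverses at least $k$ edges. Hence $\om_l=\om_l'$ for $0\le l<k$.

So $\fK_0$ contains at least $e^{kh_*}$ orbits which are $\eps_0$-separated within the time $C_2k$. Its entropy is at least $h_*/C_2$, as claimed.

By \eqref{scale}, and since $\fK_0$ is invariant under rotations of the phase, the set $\ka^{-1/2}\fK_0$ is invariant for \eqref{nlsQ}. The common factor $e^{-it}$ does not change distances between solutions, so the entropy of this set is at least $c/\ka$. The injective map \eqref{embed} sends it to a compact invariant set $\fK\subset C^\infty(\mathbf T)$ of \eqref{nls}, with
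$$
\htop(\fK)\ge c\lambda^2/\ka,\qquad \|u\|_{L^2}^2=\lambda^2/\ka\quad\text{for } u\in\fK .
$$

To prove Theorem~\ref{t_any}, we fix a large $\ka_0$ and choose $k_1,k_2$ as in Section~\ref{s_hex}. For all large $\lambda$ we have $|Q-Q_0|\le\ka_0^{-2}$, and the lower bound for the entropy tends to infinity with $\lambda$.

To prove Theorem~\ref{t_small}, we fix $k_1,k_2,\lambda$ such that $Q=Q_0$. We take $\ka_0=\lambda^2/\nu_0$ and $\nu=\lambda^2/\ka$. The bounds for the Sobolev norms follow from \eqref{shadow}. \qed

\section{Conclusions}
On every flat torus of dimension $d\ge2$ the cubic Schr\"odinger equation has solutions which are chaotic for all time, while all their Sobolev norms stay bounded. Thus chaos in this equation does not require a transfer of energy to high frequencies.

Our argument leaves several questions open. The first is whether Theorem~\ref{t_small} holds on the square torus $\T^2$. The positivity \eqref{posit} uses that $\cE$ is the lowest eigenspace in an invariant class of functions. If $\cE$ is replaced by a higher eigenspace, the operator $A$ becomes indefinite and Lemma~\ref{l_weg} does not apply.

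The second concerns the amplitude. We have found one suitable $\ka$ near each large $\ka_0$. We do not know whether every small sphere in $L^2$ contains a compact invariant set of positive entropy.

The third is whether the selection of itineraries is really needed. We expect that for most sequences $\om$ there is no solution which satisfies \eqref{shadow} for all time, but we have not proved this.

\appendix

\section{Proof of Proposition \ref{p_horse}}\label{a_horse}
Shadowing of transverse connections to saddles, on a nearby energy level, goes back to Turaev and Shilnikov \cite{TS}. For equal eigenvalues it is due to Bolotin and MacKay \cite{BM}; see also \cite{BN}. We give a direct proof of the version which we need.

We use Belitskii's theorem \cite{Bel}; for flows see \cite{HS}. It states that a smooth flow is $C^1$-conjugate to its linearisation near a hyperbolic equilibrium, provided that the eigenvalues satisfy $\Re\lambda_i\ne\Re\lambda_j+\Re\lambda_k$ whenever $\Re\lambda_j<0<\Re\lambda_k$. The eigenvalues $\pm\sqrt3$ meet this condition.

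So near each $e_k$ there are $C^1$-coordinates $(s,u)$, tangent to those in \eqref{saddle}, in which the flow of \eqref{toy} is linear. The function $H_0=H_*+\frac12$ is $C^1$ in these coordinates. It vanishes for $s=0$ and for $u=0$. As it is conserved,
$$
H_0(s,\mu u)=H_0(\sqrt\mu\,s,\sqrt\mu\,u)=\mu\,s\cdot u+o(\mu),\qquad\mu\to0^+ .
$$
Hence $\nabla_uH_0(s,0)=s$, and similarly $\nabla_sH_0(0,u)=u$.

We fix $\delta>0$ so small that each of the $24$ connections of Lemma~\ref{l_trans} meets the boxes $\{|s|,|u|\le2\delta\}$ only along its two tails. Put $\mathbf e(\phi)=\delta(\cos\phi,\sin\phi)$. Consider the level $H_0=\eps$, where $\eps\ge0$ is small. On its \emph{entry section} $|s|=\delta$, near $u=0$, we use the coordinates $(\phi,\eta)$, where $s=\mathbf e(\phi)$ and $\eta$ is the component of $u$ orthogonal to $s$. On the \emph{exit section} $|u|=\delta$ we use the analogous coordinates $(\psi,\tilde\eta)$. A connection $\gamma$ leaves a box at a point $(\psi_\gamma,0)$ and enters a box at a point $(\phi_\gamma,0)$. Both angles are multiples of $\pi/4$.

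We write $\gamma\to\gamma'$ if $\gamma'$ starts at the equilibrium where $\gamma$ ends, and $\psi_{\gamma'}-\phi_\gamma\in\{0,\pm\pi/4\}$ modulo $2\pi$. This defines a finite directed graph in which three edges leave each vertex.
\smallskip

\noindent{\it Passage near a saddle.} For $0<\mu<1$ the orbit which enters at $(\mathbf e(\phi),\mu\mathbf e(\psi))$ exits at $(\mu\mathbf e(\phi),\mathbf e(\psi))$. Let $\gamma\to\gamma'$ and let $(\phi,\psi)$ be close to $(\phi_\gamma,\psi_{\gamma'})$. Then the $\mu$-derivative of $H_0(\mathbf e(\phi),\mu\mathbf e(\psi))$ at $\mu=0$ equals $\delta^2\cos(\psi-\phi)>0$. So the equation $H_0=\eps$ defines a $C^1$-function $\mu(\phi,\psi,\eps)$, which vanishes for $\eps=0$ and is positive for $\eps>0$. Thus for $\eps>0$ the passage is described by relations
\begin{equation}\label{local}
\eta=\eta^\eps(\phi,\psi),\qquad \tilde\eta=\tilde\eta^\eps(\phi,\psi),
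\end{equation}
where $\eta^\eps,\tilde\eta^\eps\to0$ in $C^1$ as $\eps\to0$.
\smallskip

\noindent{\it Passage along a connection.} The flow along $\gamma$ defines a map $G^\eps_\gamma:(\psi,\tilde\eta)\mapsto(\phi,\eta)$, which tends to $G^0_\gamma$ in $C^1$. We have $G^0_\gamma(\psi_\gamma,0)=(\phi_\gamma,0)$. By Lemma~\ref{l_trans}, at this point
\begin{equation}\label{tr}
\p\eta/\p\psi\ne0 .
\end{equation}

\noindent{\it Coding.} For a bi-infinite path $(\gamma_k)$ in the graph consider the equations
$$
G^\eps_{\gamma_k}\big(\psi_k,\tilde\eta^\eps(\phi_{k-1},\psi_k)\big)=\big(\phi_k,\eta^\eps(\phi_k,\psi_{k+1})\big),\qquad k\in\Z .
$$
For $\eps=0$ they decouple. By \eqref{tr} the $k$-th of them has the non-degenerate solution $(\psi_k,\phi_k)=(\psi_{\gamma_k},\phi_{\gamma_k})$. For small $\eps>0$ the contraction principle in $\ell^\infty$ gives a unique nearby solution, uniformly in the path, and hence an orbit in the level $H_0=\eps$.

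The contraction couples only neighbouring indices. So if two paths agree for $|k|\le l$, then their solutions differ at $k=0,\pm1$ by at most $Ce^{-cl}$. Conversely, the orbit determines the path through its successive entries to the boxes.
\smallskip

\noindent{\it Hyperbolicity.} Fix a small $c>0$. Take a tangent vector to an entry section, at a point of one of these orbits, in the cone $|\delta\eta|\ge c|\delta\phi|$. By \eqref{local}, $|\delta\eta|+|\delta\tilde\eta|=o(1)(|\delta\phi|+|\delta\psi|)$ as $\eps\to0$. Hence
$$
|\delta\phi|+|\delta\eta|+|\delta\tilde\eta|=o(1)\,|\delta\psi| .
$$
By \eqref{tr}, at the next entry the vector lies strictly inside the same cone, and its length has grown by a factor which tends to infinity as $\eps\to0$. The same argument applies to the exit sections in reversed time. By the cone criterion, the set of constructed orbits is hyperbolic.
\smallskip

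\noindent{\it End of the proof.} The graph has a strongly connected component which no edge leaves. Since three edges start at each vertex, a vertex of this component has two different first-return loops. We label them $0$ and $1$ and keep only the paths composed of these loops. The corresponding orbits form a horseshoe $\Lambda$ in the sense of Definition~\ref{d_horse}.

As $\eps\to0$, the set $\Lambda$ approaches the union of the connections and the three equilibria. This union is compact and consists of finitely many smooth curves and points. Since a complex line has real codimension two, almost every complex line misses it. For small $\eps$ such a line also misses $\Lambda$. \qed

\section{Proof of Lemma \ref{l_clust}}\label{a_clust}
On $\Z^2$ consider the metric $d_Q(j,j')=|j-j'|+|Q(j)-Q(j')|$. If two singular sites $(k,j)$ and $(k',j')$ are joined, then $\ka|A_j-A_{j'}|\le3\Gamma$, so $|Q(j)-Q(j')|\le4\Gamma$. Hence $d_Q(j,\pm j')\le5\Gamma$ for one of the two signs. So the indices $j$ of a cluster have representatives in a set $\mathcal C\subset\Z^2$ which is connected by steps of $d_Q$-length at most $5\Gamma$.

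We claim that $|\mathcal C|\le C\Gamma^{12}$. Put $\Delta=C_3\Gamma^2$, and let $C_3$, $C_4$ be large constants. If $\mathcal C$ lies in the disc $|j|\le C_4\Delta^3$, the claim holds. Otherwise take $j\in\mathcal C$ outside this disc.

If $d_Q(j,j+l)\le\Delta$, then $|l|\le\Delta$, and the bilinear form of $Q$ satisfies $|Q(j,l)|\le C\Delta^2$. By Cramer's rule, two independent integer vectors $l$ with these properties would give $|j|\le C\Delta^3$. This is excluded if $C_4$ is large. So all these vectors are integer multiples $tl_0$ of one primitive vector $l_0$.

The function $t\mapsto Q(j+tl_0)-Q(j)$ is a quadratic polynomial with leading coefficient at least $1/2$. So its modulus is at most $\Delta$ for at most $C\sqrt\Delta$ integers $t$. Thus the $d_Q$-ball of radius $\Delta$ around $j$ contains at most $C\sqrt{C_3}\,\Gamma$ points. On the other hand, a path in $\mathcal C$ which starts at $j$ and leaves this ball has at least $\Delta/(5\Gamma)=C_3\Gamma/5$ different points in it. For large $C_3$ this is impossible. So $\mathcal C$ lies in the ball, and the claim follows.

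Each $j$ belongs to at most $2\Gamma+1$ singular sites. So a cluster has at most $C\Gamma^{13}$ sites, and its diameter is at most $C\Gamma^{14}$. \qed

\begin{thebibliography}{99}

\bibitem{Bel} G.~R. Belitskii, Functional equations and conjugacy of local diffeomorphisms of a finite smoothness class, \emph{Funct. Anal. Appl.} \textbf{7} (1973).

\bibitem{BB} M. Berti and P. Bolle, Quasi-periodic solutions with Sobolev regularity of NLS on $\T^d$ with a multiplicative potential, \emph{J. Eur. Math. Soc.} \textbf{15} (2013).

\bibitem{BC} M. Berti and C. Carminati, Chaotic dynamics for perturbations of infinite-dimensional Hamiltonian systems, \emph{Nonlinear Anal.} \textbf{48} (2002).

\bibitem{BBD} J. Bochi, C. Bonatti and L.~J. D\'iaz, Robust criterion for the existence of nonhyperbolic ergodic measures, \emph{Comm. Math. Phys.} \textbf{344} (2016).

\bibitem{BM} S. Bolotin and R.~S. MacKay, Periodic and chaotic trajectories of the second species for the $n$-centre problem, \emph{Celestial Mech. Dynam. Astronom.} \textbf{77} (2000).

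\bibitem{BN} S. Bolotin and P. Negrini, Shilnikov lemma for a nondegenerate critical manifold of a Hamiltonian system, \emph{Regul. Chaotic Dyn.} \textbf{18} (2013); arXiv:1308.4604.

\bibitem{Bou} J. Bourgain, Quasi-periodic solutions of Hamiltonian perturbations of 2D linear Schr\"odinger equations, \emph{Ann. of Math.} \textbf{148} (1998).

\bibitem{Chen} X. Chen, Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus, arXiv:2611.24906.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation, \emph{Invent. Math.} \textbf{181} (2010).

\bibitem{CW} W. Craig and C.~E. Wayne, Newton's method and periodic solutions of nonlinear wave equations, \emph{Comm. Pure Appl. Math.} \textbf{46} (1993).

\bibitem{EGK} L.~H. Eliasson, B. Gr\'ebert and S.~B. Kuksin, KAM for the nonlinear beam equation 1: small-amplitude solutions, arXiv preprint (2014).

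\bibitem{EK} L.~H. Eliasson and S.~B. Kuksin, KAM for the nonlinear Schr\"odinger equation, \emph{Ann. of Math.} \textbf{172} (2010).

\bibitem{GGMP} F. Giuliani, M. Guardia, P. Martin and S. Pasquali, Chaotic-like transfers of energy in Hamiltonian PDEs, \emph{Comm. Math. Phys.} \textbf{384} (2021), 1227--1290.

\bibitem{GIKN} A. Gorodetski, Yu. Ilyashenko, V. Kleptsyn and M. Nalsky, Nonremovable zero Lyapunov exponents, \emph{Funct. Anal. Appl.} \textbf{39} (2005).

\bibitem{GK} B. Gr\'ebert and T. Kappeler, \emph{The Defocusing NLS Equation and Its Normal Form}, European Mathematical Society, 2014.

\bibitem{HM} P. Holmes and J. Marsden, A partial differential equation with infinitely many periodic orbits: chaotic oscillations of a forced beam, \emph{Arch. Rational Mech. Anal.} \textbf{76} (1981).

\bibitem{HS} A.~J. Homburg and B. Sandstede, Homoclinic and heteroclinic bifurcations in vector fields, in \emph{Handbook of Dynamical Systems}, vol.~3, Elsevier, 2010.

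\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators}, Springer, 1966.

\bibitem{Kat} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} \textbf{51} (1980).

\bibitem{Li1} Y. Li, Smale horseshoes and symbolic dynamics in perturbed nonlinear Schr\"odinger equations, \emph{J. Nonlinear Sci.} \textbf{9} (1999).

\bibitem{Li2} Y. Li, Chaos in partial differential equations, arXiv:math/0205114.

\bibitem{Nei} A.~I. Neishtadt, The separation of motions in systems with rapidly rotating phase, \emph{J. Appl. Math. Mech.} \textbf{48} (1984).

\bibitem{PP} C. Procesi and M. Procesi, A KAM algorithm for the resonant non-linear Schr\"odinger equation, \emph{Adv. Math.} \textbf{272} (2015).

\bibitem{TL} F. Torres de Lizaur, Chaos in the incompressible Euler equation on manifolds of high dimension, \emph{Invent. Math.} \textbf{228} (2022).

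\bibitem{TS} D.~V. Turaev and L.~P. Shilnikov, On Hamiltonian systems with homoclinic curves of a saddle, \emph{Soviet Math. Dokl.} \textbf{39} (1989).

\end{thebibliography}

\end{document}
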